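\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}

\newcommand{\ddim}{\operatorname{ddim}}
\newcommand{\cdim}{\operatorname{cd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
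\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}

\title{Cohomological dimension and Diophantine dimension at a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a $p$-local form of the inequality that Serre proposed between
cohomological and Diophantine dimension. Let $F$ have characteristic
zero, and suppose that over a maximal prime-to-$p$ extension of $F$
every form of degree $d$ in more than $d_p^{\,n}$ variables is
isotropic, where $d_p$ is the $p$-part of $d$. Then $\cdim_p(F)\leq n$.
The proof constructs analogues of Pfister forms, of the largest possible
dimension, for every odd prime and every symbol length.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a prime $p$ and a field $F$ of characteristic zero. Following Lang
\cite{Lang}, one calls $F$ a $C_n$ field when a form of degree $d$ over
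$F$ is isotropic as soon as it has more than $d^n$ variables. The
smallest such $n$ is the Diophantine dimension $\ddim(F)$. Let
$\cdim_p(F)$ be the $p$-cohomological dimension of the absolute Galois
group, and let $F^{(p)}$ be the fixed field of a Sylow $p$-subgroup.
Passing to $F^{(p)}$ preserves $\cdim_p$ and does not increase $\ddim$.
Over $F^{(p)}$ even binary forms of degree prime to $p$ are isotropic,
which suggests measuring a degree $d$ by $d_p$, the largest power of $p$
dividing it. We define $\ddim_p(F)$ to be the least $n\geq 0$ such that
every form of degree $d$ over $F^{(p)}$ in more than $d_p^{\,n}$
variables is isotropic, and to be infinite if there is no such $n$.

Ax \cite{Ax} showed that cohomological dimension gives no bound on
$\ddim$. In the other direction, Serre asked whether
$\cdim_p(F)\leq\ddim(F)$ \cite[II.4.5]{Serre}. The answer is yes for
$p=2$, because a symbol of length $m$ vanishes when its Pfister form, in
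$2^m$ variables, is isotropic. For odd $p$ one would like a form with
$p^m$ variables and the same property. Reduced norms provide one when
$m\leq 2$, and Albert algebras when $p=m=3$. For longer symbols, Krashen
and Matzri \cite{KM} constructed forms of degree $p$ in $2^{m-2}p^2$
variables. These bound $\cdim_p$ by a linear function of $\ddim$, or
equally of $\ddim_p$, with slope $\log_2 p$. The number $p^m$ does
appear in Rost's chain lemma (see \cite{HW}), but there the form is
defined on a line bundle over a tower of projective bundles, and
conditions like $C_n$ say nothing about such forms.

Here we reach $p^m$ for all $p$ and $m$, at the price of a factor prime
to $p$ in the degree (Theorem~\ref{existence}), and we show that $p^m$
cannot be exceeded. We deduce that
\[ \cdim_p(F)\leq \ddim_p(F) \]
for every prime $p$ (Theorem~\ref{main}). The inequality is sharp in a
strong sense: the length of a nonzero symbol is exactly the smallest
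value of $\ddim_p$ on the extensions in which the symbol survives
(Corollary~\ref{sharp}).

This does not settle Serre's question as he posed it. The $C_n$ property
gives our hypothesis when $d$ is a power of $p$ or is prime to $p$, but
it need not do so for other degrees (Remark~\ref{gap}). We do obtain the
original inequality for a class of henselian fields
(Corollary~\ref{hensel}).

The forms are not written down. They come from a nowhere vanishing
section of a vector bundle on an affine variety, whose existence follows
from the motivic suspension theorem of Asok, Bachmann and Hopkins
\cite{ABH} once a stable Euler class is known to vanish. To see that it
vanishes we study the sphere spectrum modulo a norm variety. This step
rests on a computation of Merkurjev--Suslin \cite{MS} and Yagita
\cite{Yag}, and it borrows from the work of Vishik \cite{Vis} and
Tanania \cite{Tan} on isotropic motivic categories at the prime $2$. The
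homotopy theory is collected in two appendices.

All fields have characteristic zero. We write $k_m(F)=K^M_m(F)/p$, which
is $H^m(F,\mu_p^{\otimes m})$ by the norm residue theorem \cite{Voe},
and we call $(a_1,\ldots,a_m)\in k_m(F)$ a symbol of length $m$. Forms
are homogeneous polynomials of positive degree.

\section{Systems of forms and Milnor K-theory}

For a single form, the following notion is that of \cite{KM}.

\begin{defn}
A system of forms over $F$ \emph{splits} $\alpha\in k_m(F)$ if
$\alpha_K=0$ for every field extension $K/F$ over which the forms have a
common nontrivial zero.
\end{defn}

\begin{defn}
Let $\alpha$ be a symbol of length $m\geq1$. A \emph{Pfister system} for
$\alpha$ is a system $(f,g_1,\ldots,g_s)$ of forms in $p^m+s$ variables,
$s\geq 0$, which splits $\alpha$, and such that $\deg f=pe$ and
$\deg g_i=e$ for an integer $e$ prime to $p$. We call $e$ its
\emph{auxiliary degree}.
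\end{defn}

\begin{ex}[Kummer norms]\label{kummer}
Let $\alpha=(a_1,\ldots,a_m)$. The norm form of $F[t]/(t^p-a_1)$ is
isotropic only over fields in which $a_1$ is a $p$-th power, so it
splits $\alpha$. Substituting it repeatedly into itself gives, for each
$a\geq1$, a form of degree $p^a$ in $p^a$ variables which splits
$\alpha$.
\end{ex}

\begin{ex}[Forms of degree $p$]\label{degree p}
Suppose $\mu_p\subset F$. Quadratic Pfister forms, reduced norms of
symbol algebras, and norms of first Tits process Albert algebras are
Pfister systems with $s=0$ and $e=1$. Every symbol of length $m\geq2$ is
split by a form of degree $p$ in $2^{m-2}p^2$ variables
\cite[Section~1]{KM}.
\end{ex}

A Pfister system can be converted into single forms. The next lemma
varies the substitution argument of Lang and Nagata \cite{Lang,Nag}. The
values of the $g_i$ are fed back into the system, so that the $s$ extra
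equations are paid for only once.

\begin{lem}\label{substitution}
Suppose $\alpha$ has a Pfister system $(f,g_1,\ldots,g_s)$ of auxiliary
degree $e$, and is split by a form $\phi$ of degree $d$ in $k+s$
variables, $k\geq1$. Then $\alpha$ is split by a form of degree $pe^kd$
in $kp^m$ variables.
\end{lem}
\begin{proof}
Write the variables of the system as $(x,z)\in\A^{p^m}\times\A^s$ and
put $g=(g_1,\ldots,g_s)$. Let $x^{[r]}$ be the vector of $r$-th powers
of the coordinates of $x$. For independent vectors of variables
$x_1,\ldots,x_k\in\A^{p^m}$, set $z_0=0$ and
\[ y_i=f\big(x_i^{[e^{i-1}]},z_{i-1}\big),\qquad
   z_i=g\big(x_i^{[e^{i-1}]},z_{i-1}\big)\qquad(1\leq i\leq k). \]
Then $y_i$ and $z_i$ are homogeneous of degrees $pe^i$ and $e^i$, so
\[ \psi=\phi\big(y_1^{e^{k-1}},y_2^{e^{k-2}},\ldots,y_k,z_k^{[p]}\big) \]
is homogeneous of degree $pe^kd$. Consider a zero of $\psi$ over a field
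$K$ with $\alpha_K\neq0$. As $\phi$ splits $\alpha$, all the $y_i$ and
$z_k$ vanish there. As the system splits $\alpha$, the vanishing of
$y_i$ and $z_i$ forces that of $x_i$ and $z_{i-1}$. By descending
induction every $x_i$ is zero.
\end{proof}

We need some standard facts about the Lazard ring $\LL$, which is the
algebraic cobordism ring of $F$ \cite{LM}. Write
$\LL=\Z[x_1,x_2,\ldots]$ with $x_i$ of dimension $i$, choosing the
generators so that all Chern numbers of $v_i=x_{p^i-1}$ are divisible by
$p$. Put $v_0=p$ and $I_m=(v_0,\ldots,v_{m-1})$. Let
$[d](h)\in\LL[[h]]$ be the $d$-series of the universal formal group law.
\begin{enumerate}
\item[(L1)] A class whose Chern numbers are all divisible by $p$ lies in
$(v_0,v_1,\ldots)$, and hence in $I_m$ if its dimension is less than
$p^m-1$.
\item[(L2)] Over the domain $\LL/I_m$ the formal group law has height
$m$. Thus $[d](h)$ has order exactly $d_p^{\,m}$ modulo $I_m$.
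\end{enumerate}
Suppose $\mu_p\subset F$. By a theorem of Rost \cite{SJ,HW}, a nonzero
symbol $\alpha$ of length $m\geq 1$ has a \emph{norm variety}
$Y_\alpha$. It is smooth and projective of dimension $p^{m-1}-1$, and it
has the following properties.
\begin{enumerate}
\item[(N1)] We have $\alpha_K=0$ if and only if $(Y_\alpha)_K$ has a
closed point of degree prime to $p$.
\item[(N2)] For $1\leq i<m$ there is a smooth projective variety $Y_i$
of dimension $p^i-1$ which maps to $Y_\alpha$, and whose characteristic
number $s_{p^i-1}(Y_i)$ is not divisible by $p^2$.
\end{enumerate}
A finite extension splitting $\alpha$ has degree divisible by $p$, so
(L1) applies to the classes $[Y_i]$. With (N2) this gives
$I_m=(p,[Y_1],\ldots,[Y_{m-1}])$.

We first check that a Pfister system has as many variables as its
degrees allow.

\begin{prop}\label{upper}
Suppose $\mu_p\subset F$. If forms of degrees $d_1,\ldots,d_r$ in $N$
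variables split a nonzero symbol $\alpha$ of length $m\geq 1$, then
$N\leq\sum_j (d_j)_p^{\,m}$.
\end{prop}
\begin{proof}
Let $W$ be a connected smooth projective variety all of whose residue
fields split $\alpha$. We claim that $[W]\in I_m$, and argue by
induction on $\dim W$. If $\dim W<p^m-1$, this is (L1). In general, (N1)
and resolution of singularities give a smooth projective variety $W'$
with a map to $Y_\alpha$ and a generically finite map to $W$ of degree
$u$ prime to $p$. We use the generalized degree formula
\cite[Theorem~4.4.7]{LM} twice. For $W'\to Y_\alpha$, it writes $[W']$
as an $\LL$-linear combination of classes of resolutions of subvarieties
of $Y_\alpha$, so $[W']\in I_m$ by (L1). For $W'\to W$, it writes
$[W']-u[W]$ as a combination of classes of varieties of smaller
dimension mapping to $W$. Hence $u[W]\in I_m$, and the claim follows.

Let $X\subset\PP^{N-1}$ be the common zero locus of the forms. By the
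claim, the image of $\Omega_*(X)\to\LL$ lies in $I_m$. The top Chern
class of $\bigoplus\cO(d_j)$ is
\[ \xi=\prod_j[d_j](h)\in\Omega^*(\PP^{N-1})=\LL[h]/(h^N). \]
It vanishes off $X$, so each class $\xi h^i$ comes from $\Omega_*(X)$
and pushes forward into $I_m$. Put $D=\sum_j(d_j)_p^{\,m}$. By (L2), the
lowest term of the product modulo $I_m$ is $\lambda h^D$ with
$\lambda\notin I_m$. If $N>D$, then $\xi h^{N-1-D}$ pushes forward to
$\lambda$ modulo $I_m$, a contradiction.
\end{proof}

We now turn to existence. Let $\one$ be the sphere spectrum in the
stable motivic homotopy category $\SH(F)$. A vector bundle $V$ on a
smooth scheme $X$ has a Thom spectrum $X^{-V}$ and a \emph{stable Euler
class}
\[ \eu(V)\colon X^{-V}\to X_+\to\one, \]
in which the first map is induced by the zero section.

\begin{thm}\label{existence}
Let $p$ be odd, let $\mu_{4p}\subset F$, and let
$\alpha=(a_1,\ldots,a_m)$ with $m\geq1$. Suppose either that
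$\alpha\cup k_1(F)=0$ or that $F$ contains $\overline{\mathbb Q}$. Then
$\alpha$ has a Pfister system. Its auxiliary degree may be taken to be a
power of any given prime $\ell\neq p$.
\end{thm}
\begin{proof}
In the second case we may replace $F$ by
$\overline{\mathbb Q}(a_1,\ldots,a_m)$, which has cohomological
dimension at most $m$. So assume $\alpha\cup k_1(F)=0$. There is nothing
to prove if $\alpha=0$, and Example~\ref{kummer} covers $m=1$. Suppose
then that $\alpha\neq0$ and $m\geq2$.

Embed $Y=Y_\alpha\sqcup\Spec F(\sqrt[p]{a_1})$ in some $\PP^{v-1}$ with
$v\geq2$, and let $\widehat Y\subset\A^v$ be the affine cone over it.
Put
\[ k=2p^m,\qquad s=vk-p^m,\qquad P=\PP^{vk-1},\qquad
   V=\cO(p)\oplus\cO(1)^{\oplus s}. \]
Let $Z\subset P$ be the closed subscheme with affine cone
$\widehat Y^k$. A point of $Z$ over a field gives a point of $Y$ over
that field, so all residue fields of $Z$ split $\alpha$. By
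Proposition~\ref{euler lifts}, $\eu(V)$ lifts to the \v Cech nerve of
$Y$. Since $\dim P-\rk V=p^m-2<k$, Proposition~\ref{support} shows that
$\eu(V)$ vanishes on $P\setminus Z$.

Cut out the set $Z$ by forms whose common degree is a power of $p$, and
substitute them into one of the forms of Example~\ref{kummer}, setting
any unused variables equal to zero. This gives a form $\nu$ which
vanishes on $Z$, splits $\alpha$, and has degree a nontrivial power of
$p$. The open set $X=\{\nu\neq0\}$ is affine and lies in
$P\setminus Z$, so $\eu(V|_X)=0$. As $\dim X\leq2\rk V-4$,
Proposition~\ref{metastable} gives a nowhere vanishing section
$(\sigma_0,\ldots,\sigma_s)$ of $V|_X$.

For $b$ large, $f=\nu^{pb}\sigma_0$ and $g_i=\nu^b\sigma_i$ are forms of
degrees $pe$ and $e$, where $e=1+b\deg\nu$. Their common zeros are zeros
of $\nu$, so they split $\alpha$. Finally, $\ell$ is a unit modulo
$\deg\nu$, so $b$ can be chosen to make $e$ a power of $\ell$.
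\end{proof}

The applications go through the following version for single forms. By
Proposition~\ref{upper}, when $\alpha\neq0$ the number of variables in
it is optimal up to a factor independent of $j$.

\begin{thm}\label{single}
Let $\alpha$ and $\ell$ be as in Theorem~\ref{existence}. There is an
integer $a$ such that, for every $j\geq0$, the symbol $\alpha$ is split
by a form in at least $p^{mj}$ variables whose degree is $p^{a+j}$ times
a power of $\ell$.
\end{thm}
\begin{proof}
Take a Pfister system $(f,g_1,\ldots,g_s)$ whose auxiliary degree is a
power of $\ell$. Start from a form of Example~\ref{kummer} in
$N_0=p^a>2s$ variables, and apply Lemma~\ref{substitution} repeatedly.
The $j$-th form has degree of the required shape, and the numbers of
variables satisfy $N_{j+1}=p^m(N_j-s)$. Hence
$N_{j+1}-2s\geq p^m(N_j-2s)$, which gives $N_j\geq p^{mj}$.
\end{proof}

\begin{thm}\label{main}
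For every field $F$ of characteristic zero and every prime $p$,
\[ \cdim_p(F)\leq\ddim_p(F). \]
More precisely, fix a prime $\ell\neq p$. If for all $a,b\geq 0$ every
form of degree $p^a\ell^b$ over $F^{(p)}$ in more than $p^{an}$
variables is isotropic, then $\cdim_p(F)\leq n$.
\end{thm}
\begin{proof}
We may assume $F=F^{(p)}$. Then $\mu_p\subset F$, and $\cdim_p(F)$ is
the supremum of the $i$ with $k_i(F)\neq0$. By Example~\ref{degree p} we
have $k_i(F)=0$ once $i\geq2$ and $2^{i-2}p^2>p^n$. So $m=\cdim_p(F)$ is
finite, and we may suppose $m\geq1$. Choose a nonzero symbol $\alpha$ of
length $m$. Any form which splits $\alpha$ is anisotropic over $F$.

If $p=2$, the Pfister form of $\alpha$ gives $2^m\leq2^n$. If $p$ is
odd, then $F$ is quadratically closed and so contains $\mu_{4p}$. Also
$\alpha\cup k_1(F)=0$ by the choice of $m$. Theorem~\ref{single} now
gives $p^{mj}\leq p^{(a+j)n}$ for a fixed $a$ and all $j$. Therefore
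$m\leq n$.
\end{proof}

\begin{cor}\label{sharp}
Let $\alpha\in k_m(F)$ be a nonzero symbol, $m\geq1$. Then
\[ m=\min\{\ddim_p(K) : K/F \text{ a field extension with }\alpha_K\neq0\}. \]
\end{cor}
\begin{proof}
If $\alpha_K\neq0$, then $m\leq\cdim_p(K)\leq\ddim_p(K)$. To attain the
minimum, put $K_0=F$ and construct $K_{i+1}$ from $K_i^{(p)}$ as
follows. Run through the forms over $K_i^{(p)}$ in a well-ordered
sequence. Whenever a form does not split $\alpha$ over the field reached
so far, pass to an extension in which the form is isotropic and $\alpha$
is still nonzero. Take unions at limit stages.

The field $K=\bigcup K_i$ satisfies $K=K^{(p)}$ and $\alpha_K\neq0$. An
anisotropic form of degree $d$ over $K$ splits $\alpha_K$ by
construction. By Proposition~\ref{upper} it has at most $d_p^{\,m}$
variables.
\end{proof}

The last application concerns the ordinary $C_n$ property. Its residue
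field is arbitrary, and the value group is constrained at one prime
only.

\begin{cor}\label{hensel}
Let $K$ be a $C_n$ field which is henselian for a valuation with residue
characteristic zero and value group $\Gamma$. If
$[\Gamma:\ell\Gamma]=\ell^n$ for some prime $\ell$, then
$\cdim_p(K)\leq n$ for every prime $p$.
\end{cor}
\begin{proof}
Let $F$ be the residue field. The unramified extension $K'/K$ with
residue field $F^{(p)}$ is again $C_n$ \cite{Lang,Nag}. Let $\phi$ be a
lift to the valuation ring of $K'$ of an anisotropic form over $F^{(p)}$
of degree $d$ in $N$ variables. The nonzero values of $\phi$ have
valuation in $d\Gamma$. So $\sum t_i\phi(x_i)$ is anisotropic whenever
the valuations of the $t_i$ are distinct modulo $d\Gamma$, and we get
\begin{equation}\label{count}
N\cdot[\Gamma:d\Gamma]\leq d^n.
\end{equation}
In particular $[\Gamma:p\Gamma]=p^r$ with $r\leq n$. The Sylow
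$p$-subgroup of the inertia group is $\Z_p^r$, so
$\cdim_p(K)\leq\cdim_p(F)+r$. It remains to show $\cdim_p(F)\leq n-r$.

If $p=\ell$, then $r=n$, and \eqref{count} rules out the norm form of an
extension of $F^{(p)}$ of degree $p$. Hence $\cdim_p(F)=0$. If
$p\neq\ell$, then \eqref{count} for $d=p^a\ell^b$ reads
$N\leq p^{a(n-r)}$, and Theorem~\ref{main} applies.
\end{proof}

\begin{rem}\label{gap}
One can have $\ddim_p(F)>\ddim(F)$. By the Noether--Lefschetz theorem,
the Picard group of a very general complex surface of bidegree $(r,6)$
in $\PP^1\times\PP^2$, with $r$ large, is generated by the two
hyperplane classes. Its generic fiber is then a plane sextic over
$\mathbb C(t)$ with no point of odd degree, so
$\ddim_2(\mathbb C(t))\geq2$. To answer Serre's original question along
our lines one would need the prime-to-$p$ part of the degree in
Theorem~\ref{single} to be small. Our construction gives no such
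control.
\end{rem}

\section{Appendix: The sphere spectrum modulo a norm variety}

For $B,N\in\SH(F)$ we write $\pi_{t,w}B=[S^{t,w},B]$ and
$N_{t,w}B=\pi_{t,w}(N\wedge B)$, and we call $w$ the weight.
Connectivity refers to the homotopy $t$-structure. Suspension spectra,
the spheres $S^{t,w}$ with $t\geq w$, and $\MGL$ are connective, and
connective spectra are closed under smash products, colimits and
extensions. A connective $B$ has $\pi_{t,w}B=0$ for $t<w$
\cite{Mor:conn}. Let $H$ be the spectrum of motivic cohomology with
coefficients in $\Fp$. By the theorem of Hopkins, Morel and Hoyois
\cite{Hoy:MGL},
\[ H\simeq\MGL/(p,x_1,x_2,\ldots). \]

In this appendix $p$ is odd, $\mu_{4p}\subset F$, and
$\alpha=(a_1,\ldots,a_m)$ is a nonzero symbol with $m\geq2$ and
$\alpha\cup k_1(F)=0$. Put $L=F(\sqrt[p]{a_1})$ and
$Y=Y_\alpha\sqcup\Spec L$. Let $\cX$ be the \v Cech nerve of $Y$, that
is, the simplicial scheme with terms $Y^{j+1}$, and define $E$ by the
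cofiber sequence
\[ \cX_+\to\one\to E. \]
Then $E$ is connective and $E\wedge Y_+=0$. It is idempotent, and hence
a commutative ring spectrum. It also annihilates the dual $DY$ of $Y_+$,
since $DY$ is a retract of $DY\wedge Y_+\wedge DY$.

\begin{lem}\label{torsion}
The identity of $E$ is killed by $p$, and $I_m$ maps to zero in the ring
$\MGL_{**}E$.
\end{lem}
\begin{proof}
The Euler characteristic of $\Spec L$ factors through a spectrum
annihilated by $E$. As an element of $\pi_{0,0}\one=GW(F)$ it is the
trace form of $L$ \cite{Hoy:trace}, which is the sum of
$\langle p\rangle$ and $(p-1)/2$ hyperbolic planes. This equals $p$,
because $-1$ and $p$ are squares in $\mathbb Q(\mu_{4p})$. The other
generators $[Y_i]$ of $I_m$ come from $\MGL_{**}Y_+$.
\end{proof}

Put $c=p+p^2+\cdots+p^{m-1}$. For $J\subset\{0,\ldots,m-1\}$ define the
bidegrees
\[ |J|=\sum_{i\in J}(2p^i-1,\,p^i-1),\qquad
   \delta=(m,m-1),\qquad \theta=(2c+2,c). \]
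If $J'$ is the complement of $J$, then
\begin{equation}\label{degrees}
\delta+|J|+|J'|=\theta.
\end{equation}
In particular every $|J|$ has weight less than $c$. The next lemma is an
odd-primary counterpart of Vishik's computation for Pfister quadrics
\cite{Vis}.

\begin{lem}\label{homology}
The space $H_{**}E$ has an $\Fp$-basis with one element in bidegree
$|J|+k\theta$ for each $J$ and each $k\geq0$.
\end{lem}
\begin{proof}
By (N1), $Y_\alpha$ has a point of degree prime to $p$ over $L$. So
$\cX$ has the same motive with $\Z_{(p)}$-coefficients as the \v Cech
nerve of $Y_\alpha$. We use two known facts about this motive.
\begin{enumerate}[(i)]
\item The map $H^{i,j}(F)\to H^{i,j}(\cX)$ is bijective for $i\leq j$,
by the Beilinson--Lichtenbaum theorem. The sum of the groups
$H^{i,j}(\cX)$ with $i>j$ is a free module over
$k_*(F)/\operatorname{Ann}(\alpha)$, with one generator in bidegree
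$\delta+|J|+k\theta$ for each $J$ and each $k\geq0$. See
\cite[Theorem~8.5]{Yag}, and \cite[Theorems~1.15 and~2.1]{MS} for the
integral form.
\item Let $b=c/p$. There are a direct summand $\cR$ of the motive of
$Y_\alpha$, a motive $\cR'$, and exact triangles
\[ \cR'(b)[2b]\to\cR\to\cX,\qquad \cX(c-b)[2c-2b]\to\cR\to\cR'. \]
See \cite[Sections~5--6]{Voe}.
\end{enumerate}
In our case $k_*(F)/\operatorname{Ann}(\alpha)=\Fp$. Since
$H^{i,j}(F)=0$ for $i>j$, fact (i) says that the groups $H^{i+1,j}(E)$
have a basis indexed by the pairs $(J,k)$ with $k\geq0$, in the
positions $(i,j)=\delta+|J|+k\theta$. All these positions satisfy
$i>j>0$.

Smash the cofiber sequence $\iHom(E,H)\to H\to\iHom(\cX_+,H)$ with $E$.
The first term does not change, because
$Y_+\wedge\iHom(E,H)=\iHom(E\wedge DY,H)=0$. Writing
$T^{i,j}=\pi_{-i,-j}(E\wedge\iHom(\cX_+,H))$, we obtain an exact
sequence
\[ H^{i,j}(E)\to H_{-i,-j}E\to T^{i,j}\xrightarrow{\ \partial\ }
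   H^{i+1,j}(E)\to H_{-i-1,-j}E. \]
By connectivity, $\partial$ is bijective for $i>j$. The exact functor
$N\mapsto E\wedge\iHom(N,\Z/p)$ from motives to spectra annihilates the
motive of $Y_\alpha$, and hence $\cR$. By (ii), the groups $T^{i,j}$ are
therefore periodic with period $\theta$. Translation by $\theta$
increases $i-j$, so $T^{**}$ has a basis in the positions
$\delta+|J|+k\theta$, where now $k$ runs over all integers.

By \eqref{degrees}, the positions with $k<0$ have $j\leq0$. Hence
$\partial$ is bijective whenever $j>0$, and $H_{**}E$ vanishes in
negative weights. For $j\leq0$ we have $H^{*,j}(E)=0$, so
$H_{-i,-j}E=T^{i,j}$. The resulting basis lies in the bidegrees
$-(\delta+|J|+k\theta)=|J'|+(-k-1)\theta$ with $k<0$.
\end{proof}

The classes with $k>0$ could obstruct the vanishing of the Euler class.
We remove them by truncating in weight.

\begin{lem}\label{truncation}
The unit of $E$ factors as $\one\xrightarrow{u}A\to E$, where $A$ is
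connective, the identity of $A$ is killed by $p$, and
\begin{enumerate}[(a)]
\item the image of $u$ in $\MGL_{0,0}A$ is annihilated by $I_m$;
\item $\MGL_{t,w}A=0$ unless $t=2w$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the localizing subcategory of $\SH(F)$ generated by the spheres
of weight less than $c$, and let $A\to E$ be the colocalization of $E$
with respect to it. This map is bijective on $\pi_{*,w}$ for $w<c$, so
the unit lifts. Colocalization is an additive functor, so $p$ kills the
identity of $A$. One constructs $A$ by starting from spheres which
generate the groups $\pi_{*,w}E$, $w<c$, and repeatedly attaching cells
to kill kernels. Only spheres $S^{t,w}$ with $t\geq w$ occur in this
process, so $A$ is connective.

Let $Q$ be the quotient of $\MGL$ by all the $x_i$ other than
$v_1,\ldots,v_{m-1}$, so that $H=Q/(v_0,\ldots,v_{m-1})$. Each of
$N=\MGL,Q,H$ is built from spheres of nonnegative weight, and therefore
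\begin{equation}\label{compare}
N_{*,w}A=N_{*,w}E\qquad\text{for }w<c.
\end{equation}
Since the generators of $I_m$ have weight less than $c$, part (a)
follows from Lemma~\ref{torsion}. Motivic cohomology vanishes in
negative weights, so we also have $H_{*,w}A=0$ for $w\geq c$.

We next show that $Q_{**}A=\Fp$, in bidegree $(0,0)$. For any
$\MGL$-module $N$ and $i<m$, multiplication by $v_i$ on
$N\wedge E=N\wedge_{\MGL}(\MGL\wedge E)$ is null by
Lemma~\ref{torsion}. Hence
\[ H\wedge E\simeq\bigvee_J\Sigma^{|J|}Q\wedge E. \]
In particular $Q_{**}E$ is a summand of $H_{**}E$, so it has a
Poincar\'e series, a power series in two variables. Comparing with
Lemma~\ref{homology}, we find that $Q_{**}E$ has one basis element in
each bidegree $k\theta$, $k\geq0$. By \eqref{compare}, this proves the
assertion about $Q_{**}A$ in weights less than $c$. For $w\geq c$ we use
induction on $w$. The cofiber of $Q/p\to H$ is a finite extension of
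spectra $\Sigma^{*,j}Q$ with $0<j<c$. For these we have $0<w-j<w$, and
so $Q_{*,w-j}A=0$. Thus $(Q/p)_{*,w}A=H_{*,w}A=0$. It follows that $p$
is both zero and invertible on $Q_{*,w}A$, and this group vanishes.

For (b), fix $(t,w)$ and a positive integer $k>t-w+1$. Define $Q'$ in
the same way as $Q$, but dividing by $x_i^k$ in place of $x_i$ when
$i<k$. The cofiber of $\MGL\to Q'$ is $k$-connective, so
$\MGL_{t,w}A=Q'_{t,w}A$. But $Q'$ is a finite extension of spectra
$\Sigma^{2j,j}Q$, so this group is zero unless $t=2w$.
\end{proof}

\begin{lem}\label{hurewicz}
Let $B$ be a finite extension of spheres $S^{2j,j}$, $j\in\Z$. Then the
map $[B,A]\to[B,\MGL\wedge A]$ is injective.
\end{lem}
\begin{proof}
Let $C$ be the cofiber of $\one\to\MGL$. By the cell decomposition of
Grassmannians, $C$ is built from one cell $S^{2,1}$, attached to $\one$
by the Hopf map $\eta$, and further cells $S^{2j,j}$ with $j\geq2$. As
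$-1$ is a square in $F$, we have $2\eta=0$. Since $p$ is odd, $\eta$
acts as zero on $A$.

We claim that $\pi_{t,w}A=0$ for $t>2w$, and argue by induction on
$t-w$. For $t-w<0$ this holds by connectivity. By
Lemma~\ref{truncation}(b), the boundary map
$\pi_{t+1,w}(C\wedge A)\to\pi_{t,w}A$ is onto. A cell $S^{2j,j}$ with
$j\geq2$ contributes the group $\pi_{t+1-2j,\,w-j}A$, which is zero by
induction. So every class in $\pi_{t+1,w}(C\wedge A)$ comes from the
cell $S^{2,1}$, where the boundary map is $\eta=0$. This proves the
claim.

The kernel in the statement is a quotient of $[\Sigma B,C\wedge A]$.
This group is built from the groups $\pi_{2j+1,j}A$, so it vanishes.
\end{proof}

\begin{prop}\label{euler lifts}
Let $s\geq0$, and let $V=\cO(p)\oplus\cO(1)^{\oplus s}$ on
$P=\PP^{p^m+s-1}$. Then $\eu(V)\colon P^{-V}\to\one$ lifts to $\cX_+$.
\end{prop}
\begin{proof}
We must show that $\eu(V)$ becomes zero in $E$, and it is enough that it
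become zero in $A$. The spectrum $P^{-V}$ is a finite extension of
spheres $S^{2j,j}$, so by Lemma~\ref{hurewicz} we may test this in
$\MGL\wedge A$. Under the Thom isomorphism, the image of $\eu(V)$ in
$[P^{-V},\MGL]$ is the top Chern class $[p](h)\,h^s$. Since
$h^{p^m+s}=0$, this class lies in $I_m\cdot\MGL^{**}(P)$ by (L2). Its
product with $u$ is zero by Lemma~\ref{truncation}(a).
\end{proof}

\section{Appendix: Euler classes and nowhere vanishing sections}

Let $\pi\colon X\to\Spec K$ be a quasi-projective scheme over a field,
and let $\xi$ be a virtual vector bundle on $X$. We use the
Borel--Moore groups of the sphere spectrum
\[ B_i(X/K,\xi)=[\Sigma^i\Th(\xi),\pi^!\one]_{\SH(X)}, \]
as in \cite[Section~2]{DJK}. An integer in place of $\xi$ denotes a
trivial bundle, and we call $i+\rk\xi$ the \emph{level} of the group.
These groups have the following properties.
\begin{enumerate}
\item[(B1)] For $Z\subset X$ closed there is a long exact sequence
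\[ B_i(Z,\xi)\to B_i(X,\xi)\to B_i(X\setminus Z,\xi)\to B_{i-1}(Z,\xi). \]
\item[(B2)] For a vector bundle $W\to X$, we have
$B_i(W,\xi)=B_i(X,\xi-W)$.
\item[(B3)] Let $X\to T$ be a morphism of quasi-projective $K$-schemes.
Suppose that $B_i(X_t/K(t),\xi-\operatorname{trdeg}_KK(t))=0$ for all
points $t\in T$. Then $B_i(X/K,\xi)=0$.
\item[(B4)] All groups of negative level vanish.
\end{enumerate}
The first two are part of the formalism of six operations. For (B3), we
may assume that $T$ is reduced. By purity and continuity \cite{CD}, the
group attached to a generic point $t$ is the colimit of the groups
$B_i(X_{T'}/K,\xi)$ over the open neighborhoods $T'$ of $t$. So any
class comes from a proper closed subset of $T$, and noetherian induction
applies. Property (B4) follows from (B3) with $T=X$ and the connectivity
of the sphere spectrum.

Now let $Y\subset\PP^{v-1}$, $v\geq2$, be any smooth projective
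$F$-scheme, with affine cone $\widehat Y$ and \v Cech nerve $\cX$. Fix
$k\geq1$, and let $U\subset\PP^{vk-1}$ be the complement of the closed
subscheme with affine cone $\widehat Y^k$. Thus $U$ is the complement of
the join of $k$ copies of $Y$.

\begin{lem}\label{join}
Let $K/F$ be a field extension with $Y(K)\neq\emptyset$, and let $\xi$
be a virtual sum of the line bundles $\cO(j)$. Then $B_i(U_K/K,\xi)=0$
in levels less than $k$.
\end{lem}
\begin{proof}
We work over $K$. Call a $K$-scheme $r$-\emph{acyclic} if its groups
with trivial twist vanish in levels less than $r$, over $K$ and over
every extension of $K$. A point is $0$-acyclic by (B4). If $X$ is
$r$-acyclic, then $\A^1\times X$ is $(r+1)$-acyclic by (B2), and so is
$\Gm\times X$ by (B1).

A point $y\in Y(K)$ gives a line $\Lambda\subset\widehat Y$ through the
origin. The complement of $\Lambda\times X$ in $\widehat Y\times X$ maps
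to $Y\setminus\{y\}$, with fibers $\Gm\times X$ over the residue fields.
By (B3) and (B1), $\widehat Y\times X$ is also $(r+1)$-acyclic. It
follows that $\widehat Y^k$ is $k$-acyclic. Since $\A^{vk}$ is
$(k+1)$-acyclic, so is $\widehat U=\A^{vk}\setminus\widehat Y^k$.

The scheme $\widehat U$ is the complement of the zero section in the
line bundle $\cO(-1)$ over $U$, and $\xi$ is trivial on it. By (B1) and
(B2) there is an exact sequence
\[ B_{i+1}(\widehat U,\xi)\to B_i(U,\xi)\to B_i(U,\xi-\cO(-1)). \]
If the middle group has level less than $k$, then the left group is
zero. The right group has smaller level than the middle one. The lemma
follows by induction on the level, starting from (B4).
\end{proof}

\begin{prop}\label{support}
Let $V$ be a sum of line bundles on $P=\PP^{vk-1}$ with
$\dim P-\rk V<k$. If $\eu(V)$ lifts to $\cX_+$, then $\eu(V|_U)=0$.
\end{prop}
\begin{proof}
It suffices to show that $[U^{-V},\cX_+]=0$. The spectrum $U^{-V}$ is
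compact, and the semisimplicial skeleta filter $\cX_+$ with quotients
$\Sigma^jY^{j+1}_+$, $j\geq0$. As $Y^{j+1}$ is smooth and proper,
duality gives
\[ [U^{-V},\Sigma^jY^{j+1}_+]=B_{-j}(U\times Y^{j+1}/F,\,T_U-V). \]
This group has level less than $k$, and $T_U=\cO(1)^{\oplus vk}-\cO$ as
a virtual bundle. Also $Y$ has a point over every residue field of
$Y^{j+1}$. So the group vanishes by Lemma~\ref{join} and (B3), applied
to the projection onto $Y^{j+1}$.
\end{proof}

The final statement is the algebraic version of a classical fact about
sphere bundles in the metastable range (see \cite{Crabb}). The
topological argument carries over, given the suspension theorem of
\cite{ABH}.

\begin{prop}\label{metastable}
Let $X$ be a smooth affine $F$-variety, and let $V$ be a vector bundle
on $X$ of rank $r\geq3$ with $\dim X\leq2r-4$. If $\eu(V)=0$, then $V$
has a nowhere vanishing section.
\end{prop}
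\begin{proof}
For $q\geq3$, the fiber of $S^{2q-1,q}\to\Omega^{2,1}S^{2q+1,q+1}$ is
weakly $S^{4q-3,2q}$-cellular by \cite[Theorem~1]{ABH}, and in
particular it is $(2q-4)$-connected. The functor $\Omega^{2,1}$ lowers
connectivity by at most one \cite{Mor:book}. Taking $q=r,r+1,\ldots$, we
see that the map of connected motivic spaces
\begin{equation}\label{stabilize}
S^{2r-1,r}\to\Omega^\infty\Sigma^\infty S^{2r-1,r}
\end{equation}
has $(2r-4)$-connected fiber.

Let $S$ be the complement of the zero section of $V$, regarded as a
motivic space over $X$. Its unreduced suspension is $\Th(V)$, the two
cone points being the zero section and the base point. Let $\mathcal P$
be the motivic space over $X$ of paths between these two points in
$\Omega^\infty\Sigma^\infty\Th(V)$, and let
$\sigma\colon S\to\mathcal P$ be the canonical map. A nullhomotopy of
$\eu(V)$ is a global section $\gamma$ of $\mathcal P$.

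On an open set where $V$ is trivial, a choice of constant base point in
$\A^r\setminus0\simeq S^{2r-1,r}$ identifies $\sigma$ with the pullback
of \eqref{stabilize}. So the fiber of $\sigma$ over $\gamma$ is a
$(2r-4)$-connected sheaf of spaces on the small Nisnevich site of $X$.
This site has homotopy dimension at most $\dim X$
\cite[Theorem~3.18]{CM}, and therefore the fiber has a global section.
Hence the projection $S\to X$ has a section in the motivic homotopy
category.

The pullback of $V$ to $S$ is an extension of a bundle of rank $r-1$ by
a trivial line bundle, so its classifying map factors through
$BGL_{r-1}$ up to $\A^1$-homotopy. Composing with the section, we find
that the same is true for $V$. On a smooth affine scheme, vector bundles
are classified by motivic homotopy classes of maps
\cite{Mor:book,AHW}. It follows that $V$ has a trivial summand of rank
one.
\end{proof}

\begin{thebibliography}{AHW17}

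\bibitem[ABH]{ABH}
A.~Asok, T.~Bachmann, and M.~J. Hopkins,
\emph{On $\mathbb P^1$-stabilization in unstable motivic homotopy theory},
arXiv:2306.04631.

\bibitem[AHW17]{AHW}
A.~Asok, M.~Hoyois, and M.~Wendt,
\emph{Affine representability results in $\mathbb A^1$-homotopy theory, I: vector bundles},
Duke Math. J. \textbf{166} (2017), 1923--1953.

\bibitem[Ax65]{Ax}
J.~Ax,
\emph{A field of cohomological dimension $1$ which is not $C_1$},
Bull. Amer. Math. Soc. \textbf{71} (1965), 717.

\bibitem[CD19]{CD}
D.-C. Cisinski and F.~D\'eglise,
\emph{Triangulated categories of mixed motives},
Springer, 2019.

\bibitem[CM21]{CM}
D.~Clausen and A.~Mathew,
\emph{Hyperdescent and \'etale $K$-theory},
Invent. Math. \textbf{225} (2021), 981--1076.

\bibitem[Cra80]{Crabb}
M.~C. Crabb,
\emph{$\mathbb Z/2$-homotopy theory},
London Math. Soc. Lecture Note Ser. 44, Cambridge Univ. Press, 1980.

\bibitem[DJK21]{DJK}
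F.~D\'eglise, F.~Jin, and A.~A. Khan,
\emph{Fundamental classes in motivic homotopy theory},
J. Eur. Math. Soc. \textbf{23} (2021), 3935--3993.

\bibitem[HW19]{HW}
C.~Haesemeyer and C.~A. Weibel,
\emph{The norm residue theorem in motivic cohomology},
Ann. of Math. Stud. 200, Princeton Univ. Press, 2019.

\bibitem[Hoy14]{Hoy:trace}
M.~Hoyois,
\emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula},
Algebr. Geom. Topol. \textbf{14} (2014), 3603--3658.

\bibitem[Hoy15]{Hoy:MGL}
M.~Hoyois,
\emph{From algebraic cobordism to motivic cohomology},
J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[KM15]{KM}
D.~Krashen and E.~Matzri,
\emph{Diophantine and cohomological dimensions},
Proc. Amer. Math. Soc. \textbf{143} (2015), 2779--2788.

\bibitem[Lan52]{Lang}
S.~Lang,
\emph{On quasi algebraic closure},
Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem[LM07]{LM}
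M.~Levine and F.~Morel,
\emph{Algebraic cobordism},
Springer, 2007.

\bibitem[MS10]{MS}
A.~Merkurjev and A.~Suslin,
\emph{Motivic cohomology of the simplicial motive of a Rost variety},
J. Pure Appl. Algebra \textbf{214} (2010), 2017--2026.

\bibitem[Mor05]{Mor:conn}
F.~Morel,
\emph{The stable $\mathbb A^1$-connectivity theorems},
$K$-Theory \textbf{35} (2005), 1--68.

\bibitem[Mor12]{Mor:book}
F.~Morel,
\emph{$\mathbb A^1$-algebraic topology over a field},
Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[Nag57]{Nag}
M.~Nagata,
\emph{Note on a paper of Lang concerning quasi algebraic closure},
Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{30} (1957), 237--241.

\bibitem[Ser94]{Serre}
J.-P. Serre,
\emph{Cohomologie galoisienne},
5th ed., Lecture Notes in Math. 5, Springer, 1994.

\bibitem[SJ06]{SJ}
A.~Suslin and S.~Joukhovitski,
\emph{Norm varieties},
J. Pure Appl. Algebra \textbf{206} (2006), 245--276.

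\bibitem[Tan21]{Tan}
F.~Tanania,
\emph{Isotropic stable motivic homotopy groups of spheres},
Adv. Math. \textbf{383} (2021), 107696.

\bibitem[Vis22]{Vis}
A.~Vishik,
\emph{Isotropic motives},
J. Inst. Math. Jussieu \textbf{21} (2022), 1271--1330.

\bibitem[Voe11]{Voe}
V.~Voevodsky,
\emph{On motivic cohomology with $\mathbf Z/l$-coefficients},
Ann. of Math. \textbf{174} (2011), 401--438.

\bibitem[Yag12]{Yag}
N.~Yagita,
\emph{Algebraic $BP$-theory and norm varieties},
Hokkaido Math. J. \textbf{41} (2012), 275--316.

\end{thebibliography}

\end{document}
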